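# Lax's entropy problem and the Lions–Perthame–Tadmor conjecture for multidimensional scalar conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponent of the Kolmogorov $\varepsilon$-entropy of the set of entropy solutions of a scalar conservation law, in every space dimension and for every smooth nondegenerate flux. For the $d$-dimensional Burgers equation the entropy is $\varepsilon^{-d(d+1)/2+o(1)}$. The proof rests on an anisotropic regularity estimate, which also proves the Lions–Perthame–Tadmor conjecture for smooth fluxes.

## 1. Introduction

Let $f\in C^\infty(\mathbb R;\mathbb R^d)$, and let $u(t)=S_tu_0$ be the entropy solution [Kr] of
$$\partial_tu+\operatorname{div}_xf(u)=0,\qquad |u_0|\le1. \tag{1}$$
We assume that $f$ has *type $k$*: the vectors $f''(v),\dots,f^{(k+1)}(v)$ span $\mathbb R^d$ for every $v\in[-1,1]$. The usual nondegeneracy condition,
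$$|\{v\in[-1,1]:|\tau+\xi\cdot f'(v)|<\delta\}|\le C\delta^\alpha\qquad\text{for }|(\tau,\xi)|=1, \tag{2}$$
implies type $k=\lfloor1/\alpha\rfloor$. Otherwise some $\tau+\xi\cdot f'$ would vanish to order $k+1$ at a point, forcing $\alpha\le1/(k+1)$. The model case is the Burgers flux $f=(u^2/2,\dots,u^{d+1}/(d+1))$, with $k=d$ and $\alpha=1/d$.

Fix $T>0$ and put
$$\mathcal K_T=\{S_Tu_0:\ u_0\in L^\infty(\mathbb T^d),\ |u_0|\le1\}.$$
Let $H_\varepsilon$ be the binary logarithm of the least number of $L^1$ balls of radius $\varepsilon$ that cover $\mathcal K_T$. Lax [La] proposed estimating such entropies as a benchmark for the resolution of numerical methods.

### Known results

*Entropy.* For $d=1$ and uniformly convex flux, the entropy has order $\varepsilon^{-1}$, by De Lellis–Golse [DG] and Ancona–Glass–Nguyen [AGN1]. There are extensions to degenerate fluxes [AGN2, CDN] and to numerical schemes [ABC], all in one dimension. For $d\ge2$, the only upper bounds I know come from regularity: a uniform $W^{s,1}$ estimate gives $H_\varepsilon\lesssim\varepsilon^{-d/s}$.

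*Regularity.* Under (2), Lions, Perthame and Tadmor [LPT] proved $u\in W^{s,1}_{\rm loc}$ for $s<\alpha/(2+\alpha)$, and conjectured it for all $s<\alpha$. Tadmor–Tao [TT] reach $\alpha/(1+2\alpha)$ under an additional hypothesis; see Gess–Lamy [GL] for further refinements. For the Burgers flux these results give at best $s<1/(d+2)$, hence the entropy exponent $d(d+2)$.

The conjectured range cannot be enlarged beyond $\alpha$ [DW, Ju]. It is known for broad classes of fluxes in one dimension [Ja, BGJ, Ma]. A proof in higher dimensions was announced in the 2018 preprint [Pr]. I have not checked that argument and do not use it; recent work [CHJ] still refers to the statement as a conjecture. For the Burgers flux, even the conjecture gives only the entropy exponent $d^2$.

### New results

Let $k_i(v)$ be the least $j$ such that $f''(v),\dots,f^{(j+1)}(v)$ span a space of dimension $i$. Put
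$$Q=\max_{|v|\le1}\big(k_1(v)+\dots+k_d(v)\big).$$
For the Burgers flux, $Q=d(d+1)/2$.

**Theorem 1.** For every $\eta>0$ and all small $\varepsilon$,
$$C^{-1}\varepsilon^{-Q}\le H_\varepsilon\le C_\eta\,\varepsilon^{-Q-\eta}.$$

The next two theorems do not require periodicity, and their constants are independent of $u_0$. Let $D\subset(0,\infty)\times\mathbb R^d$ be compact.

**Theorem 2.** For every $s<1/k$ and all small $h\in\mathbb R^{1+d}$,
$$\|u(\cdot+h)-u\|_{L^k(D)}\le C|h|^s.$$
In particular, under (2), $u\in W^{s,1}_{\rm loc}((0,\infty)\times\mathbb R^d)$ and $u(t)\in W^{s,1}_{\rm loc}(\mathbb R^d)$ for all $s<\alpha$ and $t>0$.

Both upper bounds follow from the next statement. With $a=(1,f')$, let
$$\Pi(c,b)=\Big\{\sum_{j=0}^ks_jb^ja^{(j)}(c):\ |s_j|<1\Big\}.$$

**Theorem 3.** Let $0<p<1$ and $\eta>0$. For all $0<b\le1$ and $r>0$ there is a closed set $Z_{b,r}\subset D$, with $|Z_{b,r}|\le Cr^pb^{-\eta}$, having the following property. For each $z\in D\setminus Z_{b,r}$ there is $c\in b\mathbb Z\cap[-1,1]$ such that $z+r\Pi(c,b)\subset\{t>0\}$ and $|u-c|\le3b$ a.e. on $z+r\Pi(c,b)$.

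The endpoints $\eta=0$ and $s=1/k$, and non-smooth fluxes, are not treated.

### Method

Rim and Welper [RW] benchmark linear parametric transport by encoder–decoder pairs whose encoder sees the problem instance rather than the output. They obtain entropy lower bounds by switching on and off disjoint bumps carried by characteristics. We apply this scheme to (1). Our lower bound is their construction, with the state $u$ in the role of the parameter. For the upper bound, the encoder inspects the instance and describes the solution at a favourable earlier time, and the decoder runs the equation from there.

Theorem 3 makes this encoder efficient, and its proof is the main new work. Kruzhkov's inequality gives a measure recording where $u$ crosses one of its translates. Its mass is bounded by the modulus of continuity of $u$. Where it is small, the translates in one direction can be sorted into solutions of bounded variation in that direction. At small scales these resemble solutions in one dimension fewer. Induction on $d$ then gives a self-improving estimate.

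The anisotropic scaling appears in [COW, Si]. The notion of a regularity scale is borrowed from Cheeger–Naber [CN], and ordered families of solutions appear in Brenier [Br].

## 2. Solutions and cells

In §§2–6 we work in $\mathbb R^{d+1}$, and $B_r$ is the open ball of radius $r$ about $0$. A *field* is a smooth map $a:\mathbb R\to\mathbb R^{d+1}$ with $\det(a,a',\dots,a^{(d)})\ne0$ everywhere. Let $A'=a$. The model field is $\gamma(v)=(1,v,\dots,v^d)$.

A *solution* on a bounded open set $\Omega$ is a measurable $u:\Omega\to[-1,1]$ with
$$\operatorname{div}A(u)=0,\qquad m_u(\cdot,v):=-\operatorname{div}A(u\vee v)\ge0\quad\text{for all }v\in\mathbb R.$$
These are Kruzhkov's conditions. For test functions $\psi$,
$$\int\psi\,dm_u(\cdot,v)=\int_{\{u>v\}}\nabla\psi\cdot\Big(\int_v^ua\Big)=\int_{\{u<v\}}\nabla\psi\cdot\Big(\int_u^va\Big). \tag{3}$$
Thus the dissipation $\mathsf D_u=\int m_u(\cdot,v)\,dv$ is uniformly bounded on compact sets. Also, $m_u(\cdot,v)$ vanishes on any open set where $u\le v$, and on any open set where $u\ge v$. Differentiation in $v$ gives
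$$a(v)\cdot\nabla\mathbf 1_{u>v}=\partial_vm_u. \tag{4}$$

### Crossing

For solutions $u,w$, put $\kappa[u,w]=-\operatorname{div}A(u\vee w)$.

**Lemma 1.** The distribution $\kappa[u,w]$ is a nonnegative measure, and
$$\int\psi\,d\kappa[u,w]\le C\int|\nabla\psi|\,|u-w|. \tag{5}$$
If solutions $u_1,\dots,u_N$ satisfy $\kappa[u_i,u_j]=0$ for all $i,j$, then each of their pointwise order statistics is a solution.

*Proof.* The vector field $A(u(z)\vee w(z')\vee v)$ has nonpositive divergence in $z$ and in $z'$. Add the two inequalities, test with $\psi(z)\varphi_h(z-z')$ for a mollifier $\varphi_h$, and let $h\to0$. This gives $\operatorname{div}A(u\vee w\vee v)\le0$. Likewise $\operatorname{div}A(u\wedge w\wedge v)\ge0$. Taking $v=-1$ gives $\kappa\ge0$, and subtracting $\operatorname{div}A(w)=0$ gives (5).

If $\kappa[u,w]=0$, then $u\vee w$ and $u\wedge w$ are weak solutions. By the two inequalities above, they are solutions. For a third solution $g$,
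$$\kappa[u\vee w,g]+\kappa[u\wedge w,g]=\kappa[u,g]+\kappa[w,g],$$
and all four terms are nonnegative. Moreover $\kappa[u\vee w,u\wedge w]=0$. So replacing two members of the family by their minimum and maximum preserves the hypothesis. A finite sequence of such replacements (bubble sort) sorts the family at every point. ∎

### Cells

For $|c|\le2$ and $0<b\le1$, let $M_{c,b}$ be the matrix with columns $b^ja^{(j)}(c)/j!$, $0\le j\le d$. Put
$$a_{c,b}(v)=M_{c,b}^{-1}a(c+bv).$$
By Taylor's formula, $a_{c,b}\to\gamma$ in $C^\infty_{\rm loc}$ as $b\to0$, uniformly in $c$. Also $\gamma_{c,b}=\gamma$.

Fix a field $a^\circ$. The family $\mathcal A$ consisting of $a^\circ$, $\gamma$ and all $a^\circ_{c,b}$ is compact. All fields below belong to $\mathcal A$, and constants are uniform over $\mathcal A$.

Let $E(c,b)$ be the interior of the convex hull of $\{\pm a(v):|v-c|\le b\}$. The curves $a_{c,b}$ and their limit $\gamma$ form a compact family, and each spans $\mathbb R^{d+1}$ on $[-1,1]$. Hence, for some $C_0\ge1$,
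$$C_0^{-1}M_{c,b}B_1\subset E(c,b)\subset C_0M_{c,b}B_1,\qquad B_{b^d/C}\subset E(c,b)\subset B_C. \tag{6}$$
Since $a_{c,b}$ is uniformly bounded on $[-N,N]$, we have $a(v)\in C_NE(c,b)$ for $|v-c|\le Nb$. In particular,
$$E(c',b')\subset C_NE(c,b)\qquad\text{if }|c-c'|+b'\le Nb. \tag{7}$$

A *$(b,r)$-cell* of $u$, with centre $z$ and level $c$, is a set $P=z+rE(c,b)\subset\Omega$ on which $|u-c|\le b$ a.e. The *regularity scale* is
$$R_b(z)=R_b[u](z)=\sup\{r:\ u\text{ has a }(b,r)\text{-cell centred at }z\},$$
with $\sup\emptyset=0$.

Limits of cells are cells, so $R_b[u](z)$ is upper semicontinuous in $(u,z)\in L^1\times\Omega$. Intersecting cells with the same $b$ have levels within $2b$ of each other. Therefore (7) gives, for a cell as above,
$$r/2\le R_b\le R_b(z)+Cr\qquad\text{on }z+\tfrac r2E(c,b). \tag{8}$$
It also gives
$$R_{b'}\ge R_b/C_N\qquad\text{for }b\le b'\le Nb. \tag{9}$$

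Our main estimate is the following.

**Proposition.** For every field, every $0<p<1$ and every $\eta>0$, all solutions on $B_4$ satisfy
$$\int_{B_1}R_b^{-p}\le Cb^{-\eta}\qquad(0<b\le1). \tag{10}$$

### Normalization and covering

Put $\lambda=1/(4C_0)$. For a cell $P=z+rE(c,b)$, define
$$\Phi(\zeta)=z+\lambda rM_{c,b}\zeta,\qquad u_P=\frac{u\circ\Phi-c}{b},\qquad P^\circ=\Phi(B_1).$$
Then $\Phi(B_4)\subset P$, and $u_P$ is a solution on $B_4$ with field $a_{c,b}$. We normalize only when $a$ is $a^\circ$ or $\gamma$, so this field lies in $\mathcal A$. The *core* $P^\circ$ lies between $z+C^{-1}rE(c,b)$ and $z+\frac r4E(c,b)$.

Changing variables gives, for $0<\beta\le1$ and Borel $V\subset B_4$,
$$R_{\beta b}[u]\circ\Phi\ge\lambda rR_\beta[u_P],\qquad \mathsf D_{u_P}(V)\asymp\frac r{b^2|P|}\,\mathsf D_u(\Phi V). \tag{11}$$
Similarly, for $|\zeta|\le1$,
$$\kappa[u_P,u_P(\cdot+\zeta)](B_3)\asymp\frac r{b|P|}\,\kappa[u,u(\cdot+\lambda rM_{c,b}\zeta)](\Phi B_3). \tag{12}$$

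**Lemma 2.** Let $\rho=\min(R_b,\ell)$ with $\ell>0$, and let $S\subset\{r<\rho\le2r\}$. There is a finite family of $(b,r)$-cells, centred in $S$ and with overlap at most $C$, whose cores cover $S$. On each core, $\rho\asymp r$.

*Proof.* Choose cells successively, each centred at a point of $S$ outside the earlier cores. If several of these cells share a point, their norms are comparable by (7). In any one of these norms, their centres are $r/C$-separated and lie within $Cr$ of that point. This bounds the overlap, so the process stops by volume. The last claim follows from (8). ∎

## 3. Compactness

In §§3–5, $d\ge1$. The next lemma combines velocity averaging [LPT] with Silvestre's De Giorgi estimate [Si]. We include a proof because the field varies.

**Lemma 3.** Let $u_j$ be solutions on $\Omega$ with fields $a_j\to a$. A subsequence converges in $L^1$ to a solution $u$ with field $a$. If $|u-c|\le b$ on an open set $U$, then along this subsequence $\limsup_j\|u_j-c\|_{L^\infty(V)}\le b$ for every $V\Subset U$.

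*Proof.* For a solution $w$, take $\psi\in C_c^\infty(\Omega)$ and $\phi\in C_c^\infty(-2,2)$. Put $g=\psi(z)\phi(v)\mathbf 1_{w>v}$ and $\bar g=\int g\,dv$. By (4), $a\cdot\nabla g=\partial_v\mu_1+\mu_0$, where
$$\mu_1=\psi\phi m_w,\qquad\mu_0=\phi\mathbf 1_{w>v}\,a\cdot\nabla\psi-\psi\phi'm_w.$$
Let $N$ be the sum of the total variations of these measures, and set
$$\bar g_\tau(z)=\frac1\tau\int_0^\tau\!\!\int g(z+sa(v),v)\,dv\,ds,\qquad\Delta_h=\varphi_{h/2}-\varphi_h.$$
Integrating the equation along lines, and then by parts in $v$, gives
$$\|(\bar g-\bar g_\tau)*\Delta_h\|_1\lesssim N(\tau+\tau^2/h).$$

For unit $\xi$, the determinant condition gives the standard sublevel bound $|\{|v|\le2:|\xi\cdot a(v)|<\delta\}|\lesssim\delta^{1/d}$, uniformly in $\mathcal A$. By Cauchy–Schwarz,
$$|\widehat{\bar g_\tau}(\xi)|\lesssim(\tau|\xi|)^{-1/(2d)}\|\hat g(\xi,\cdot)\|_2.$$
Hence $\|\bar g_\tau*\Delta_h\|_2\lesssim(h/\tau)^{1/(2d)}\|g\|_2$. Take $\tau=h^{2/3}$ and sum over the scales $h,h/2,\dots$. For $h\le1$ we obtain
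$$\bar g-\bar g*\varphi_h=e_1+e_2,\qquad\|e_1\|_1\lesssim h^{1/3}N,\qquad\|e_2\|_2^2\lesssim h^{1/(3d)}\|g\|_2^2. \tag{13}$$
With $\phi=1$ on $[-1,1]$, this proves compactness. The limit is a solution because the defining conditions pass to $L^1$ limits.

Now suppose $u\le v_0$ on a ball of radius $2\ell$, where $-1\le v_0<1$. Fix $0<\delta<1$. Let $B^i$ be the concentric ball of radius $\ell(1+2^{-i})$. For $w=u_j$, put
$$v_i=v_0+\delta(1-2^{-i}),\qquad Y_i=|\{w>v_i\}\cap B^i|.$$
Choose $0\le\psi\le1$, equal to $1$ on $B^{i+1}$ and supported in the ball halfway between $B^{i+1}$ and $B^i$. Choose $\phi\ge0$ of integral $1$, supported in $(v_i,v_{i+1})$. With the usual derivative bounds on these cutoffs, (3) gives $N+\|g\|_2^2\le C^iY_i$.

We have $\|\bar g\|_1\le Y_i$, and $\bar g=1$ on $\{w>v_{i+1}\}\cap B^{i+1}$. Take $h=CY_i^{1/(d+1)}$, so that $\bar g*\varphi_h\le1/3$. If $Y_1$ is small, (13) and Chebyshev's inequality give
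$$Y_{i+1}\le C^iY_i^{1+1/(3d(d+1))},$$
and hence $Y_i\to0$. Since $Y_1\to0$ as $j\to\infty$, we get $u_j\le v_0+\delta$ on the ball of radius $\ell$ for large $j$. Lower bounds are symmetric. ∎

**Lemma 4.** Consider solutions on $B_4$, and let $0<\beta\le1$ and $0<p<1$.

(a) There are $c_0\in(0,1)$, independent of $\beta$, and $\delta_\beta>0$ such that $\mathsf D_u(B_4)\le\delta_\beta$ implies $R_\beta(0)>c_0$.

(b) $|\{R_\beta\le r\}\cap B_2|\le C_\beta r$ for all $r>0$.

(c) If $a_j\to a$ and $u_j\to u$ in $L^1$, then, with $C$ independent of $\beta$,
$$\limsup_j\int_{B_1}R_\beta[u_j]^{-p}\le C\int_{B_1}R_{\beta/2}[u]^{-p}.$$

*Proof.* In the situation of (c), let $z+rE_a(c,\beta/2)$ be a cell of $u$. By (7), for large $j$ the set $z+C^{-1}rE_{a_j}(c,\beta)$ lies in $z+\frac r2E_a(c,\beta/2)$. By Lemma 3 it is then a cell of $u_j$. Hence
$$\liminf_jR_\beta[u_j](z)\ge C^{-1}R_{\beta/2}[u](z). \tag{14}$$

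(a) First suppose $\mathsf D_u=0$. By (4), $\{u>v\}$ is invariant within $B_4$ under translation along $a(v)$. This holds for a.e. $v$, and then for every $v$ by right continuity.

Fix $\ell>0$ with $\ell|a|\le1$ on $[-2,2]$. Let $[v_-,v_+]=[c'-b',c'+b']\subset[-2,2]$, and let $h\in\ell E(c',b')$. Write $h=\sum s_ia(v_i)$ with $v_i\in[v_-,v_+]$ and $\sum|s_i|\le\ell$. Perform these translations once in decreasing order of $v_i$ and once in increasing order. For a.e. $z\in B_2$ this gives
$$u(z)>v_+\Rightarrow u(z+h)>v_-,\qquad u(z)\le v_-\Rightarrow u(z+h)\le v_+.$$
By Fubini, for a.e. $z$ these implications hold for all rational $v_\pm$ and a.e. $h$.

Apply them to intervals of length at least $\beta/2$ inside $(u(z)-\beta,u(z))$ and $(u(z),u(z)+\beta)$. By (7), $R_\beta(z)\ge C^{-1}$, uniformly in $\beta$. Upper semicontinuity extends this bound to $z=0$. Part (a) now follows by contradiction from Lemma 3 and (14).

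(b) Let $r\le1/4$ and $z\in B_2$. Applied to $u(z+r\,\cdot)$, part (a) shows that $R_\beta(z)\le c_0r$ implies $\mathsf D_u(z+B_{4r})>\delta_\beta r^d$. Integrate in $z$ and use $\mathsf D_u(B_3)\le C$.

(c) By (b), the functions $R_\beta[u_j]^{-p}$ are uniformly integrable. Apply the reverse Fatou lemma and (14). ∎

## 4. An iteration lemma

Call a class $\mathcal C$ of $\gamma$-solutions on $B_4$ *good* if (10) holds uniformly on $\mathcal C$ for all $p$ and $\eta$.

**Lemma 5.** Let $\mathcal C$ be good. Let $\mathcal U$ be a class of solutions on $B_4$ with a fixed field, either $a^\circ$ or $\gamma$. Suppose nonnegative measures $\nu^u_{b,r}$ on $B_2$ are given, for $u\in\mathcal U$ and $b,r\in(0,1]$, with this property:

$(*)$ Whenever $P_j\subset B_2$ is a $(b_j,r_j)$-cell of $u_j\in\mathcal U$, with $b_j\to0$ and $r_j\nu^{u_j}_{b_j,r_j}(P_j)/|P_j|\to0$, every $L^1$ limit point of $(u_j)_{P_j}$ belongs to $\mathcal C$.

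Let $\sigma\ge0$. If $u\in\mathcal U$ satisfies $\nu^u_{b,r}(B_2)\le\Lambda b^{-\sigma}$ for all $b,r$, then for all $0<p<1$ and $\eta>0$,
$$\int_{B_1}R_b^{-p}\le C(1+\Lambda)b^{-\sigma-\eta},$$
with $C$ independent of $u$, $\Lambda$ and $b$.

*Proof.* Fix $K\ge2$. By $(*)$, Lemma 3 and Lemma 4(c), an argument by contradiction gives $b_0,\delta>0$ such that
$$\int_{B_1}R_{1/K}[u_P]^{-p}\le CK^{\eta/2}$$
for every $(b,r)$-cell $P\subset B_2$ with $b\le b_0$ and $r\nu^u_{b,r}(P)\le\delta|P|$. Here $C$ is independent of $K$, because $\mathcal C$ is good. For every other cell the integral is at most $C_K$, by Lemma 4(b). By (11), all cells in $B_2$ with $b\le b_0$ and $r\le1$ therefore satisfy
$$\int_{P^\circ}R_{b/K}^{-p}\le CK^{\eta/2}r^{-p}|P|+C_Kr^{1-p}\nu^u_{b,r}(P). \tag{15}$$

Choose $\ell\le1$ such that $\ell E(c,b)\subset B_{1/2}$ for all $c,b$. Put
$$b_i=b_0K^{-i},\qquad U_i=B_{1+2^{-i}},\qquad\rho_i=\min(R_{b_i},\ell2^{-i}),\qquad J_i=\int_{U_i}\rho_i^{-p}.$$
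By Lemma 4(b), $J_0\le C_K$ and $\rho_i>0$ a.e.

For each dyadic $r$, apply Lemma 2 to $U_{i+1}\cap\{r<\rho_i\le2r\}$. The resulting cells lie in $U_i$, and their cores cover almost all of $U_{i+1}$. Since $\rho_i\asymp r$ on the cores,
$$\sum_r\sum_Pr^{-p}|P|\le CJ_i.$$
By bounded overlap for each $r$, and since $p<1$,
$$\sum_r\sum_Pr^{1-p}\nu^u_{b_i,r}(P)\le C\Lambda b_i^{-\sigma}.$$
Now $\rho_{i+1}^{-p}\le R_{b_{i+1}}^{-p}+2\rho_i^{-p}$, so (15) gives
$$J_{i+1}\le(CK^{\eta/2}+2)J_i+C_K\Lambda b_i^{-\sigma}.$$
Choose $K$ so that the bracket is at most $K^\eta$. Then $J_i\le C(1+\Lambda)K^{i(\sigma+\eta)}$. The remaining values of $b$ follow from (9). ∎

## 5. Transfer from an ordered family

Write $\mathbb E$ for integration over $\theta\in(0,1)$.

**Lemma 6.** Let $(u_\theta)$ and $(q_\theta)$ be measurable families of $\gamma$-solutions on $B_{5/2}$. Suppose that $q_\theta$ is nondecreasing in $\theta$, and that for a.e. $z$ the functions $\theta\mapsto u_\theta(z)$ and $\theta\mapsto q_\theta(z)$ have the same distribution. Suppose that, for all $0<p<1$ and $\eta>0$,
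$$\mathbb E\int_{B_2}R_b[q_\theta]^{-p}\le C_{p,\eta}b^{-\eta}.$$
Then the same estimates hold for $\mathbb E\int_{B_{3/2}}R_b[u_\theta]^{-p}$, with constants depending only on $d$, the exponents and the given constants.

*Proof.* Put $c_1=\lambda c_0$. For $K\ge2$, define
$$Y_\theta=\{z\in B_{3/2}:\ R_b[u_\theta](z)>r,\ \ R_{b/K}[u_\theta](z)\le c_1r\}.$$
We first prove
$$\mathbb E|Y_\theta|\le C_Kr^p\,\mathbb E\int_{B_2}R_b[q_\theta]^{-p}. \tag{16}$$
Since $R_b$ is bounded above, we may assume that $r$ is less than a small fixed constant.

*Step 1: a common grid.* For each $c\in b\mathbb Z\cap[-1,1]$, take a maximal $r$-separated subset of $B_{3/2}$ in the norm with unit ball $E(c,b)$. The corresponding sets $G=z_G+rE(c,b)$ cover $B_{3/2}$. Each $G$ carries its label $c$, and $LG$ denotes its dilate about $z_G$.

By (7), fix $L\ge2$ such that $E(c',b)\subset(L-1)E(c'',b)$ whenever $|c'-c''|\le4b$. For each label, the sets $2LG$ have bounded overlap, and they lie in $B_{7/4}$. For a solution $w$, put
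$$\mathsf v_G(w)=|G\cap\{|w-c|\le b\}|,\qquad\mathsf d_G(w)=\frac r{b^2}\int_{|v-c|\le3b}m_w(LG,v)\,dv.$$

Suppose $Y_\theta\cap G\cap\{|u_\theta-c|\le b\}$ has positive measure. Take a $(b,r)$-cell $P$ centred at a density point belonging to this set. Its level is within $2b$ of $c$, so $P\subset LG$. By (11), $R_{1/K}[(u_\theta)_P](0)\le c_0$. Lemma 4(a) and (11) then give $|G|\le C_K\mathsf d_G(u_\theta)$. Consequently
$$|Y_\theta|\le C_K\sum_G\min\big(\mathsf v_G(u_\theta),\mathsf d_G(u_\theta)\big).$$
The expectations of $\mathsf v_G$ and $\mathsf d_G$ depend only on the pointwise distributions; for $\mathsf d_G$ this follows from (3). Hence
$$\mathbb E|Y_\theta|\le C_K\sum_G\min\big(\mathbb E\,\mathsf v_G(q_\theta),\ \mathbb E\,\mathsf d_G(q_\theta)\big). \tag{17}$$

*Step 2: use of the ordering.* Let $X_\theta=\{R_b[q_\theta]\le4L^2r\}$, and put
$$\mathsf x_G(\theta)=|X_\theta\cap2LG\cap\{|q_\theta-c|\le3b\}|,$$
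$$\mathsf y_G(\theta)=\frac r{b^2}\int_{|v-c|\le3b}m_{q_\theta}\big(LG\cap\{R_b[q_\theta]>r\},v\big)\,dv.$$
We claim that each minimum in (17) is at most $C\,\mathbb E(\mathsf x_G+\mathsf y_G)$. We use the following observation, for $j=1$ or $3$.

(O) If $(2LG\cap\{|q_\theta-c|\le jb\})\setminus X_\theta$ has positive measure, then $|q_\theta-c|\le(j+2)b$ a.e. on $2LG$, and $R_b[q_\theta]>r$ on $2LG$.

Indeed, a density point $z$ belonging to that set is the centre of a $(b,4L^2r)$-cell whose level satisfies $|c'-c|\le(j+1)b$. By the choice of $L$, we have $2LG\subset z+4L(L-1)rE(c',b)$. This proves (O).

If $G\cap\{|q_\theta-c|\le b\}\subset X_\theta$ up to null sets for every $\theta$, then $\mathsf v_G(q_\theta)\le\mathsf x_G(\theta)$, and the claim holds.

Otherwise (O) gives a $\theta_0$ with $|q_{\theta_0}-c|\le3b$ on $2LG$. On $2LG$ we then have
$$q_\theta\le c+3b\quad(\theta\le\theta_0),\qquad q_\theta\ge c-3b\quad(\theta\ge\theta_0).$$
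Take a cutoff $\psi\ge0$, equal to $1$ on $LG$ and supported in $2LG$, with $|h\cdot\nabla\psi|\le C/r$ for $h\in E(c,b)$. For $|v-c|\le3b$, use the first formula in (3) when $\theta\le\theta_0$, and the second when $\theta\ge\theta_0$. In both cases the integrand is bounded by $Cb/r$ and vanishes outside $\{|q_\theta-c|\le3b\}$. Thus, for every $\theta$,
$$\mathsf d_G(q_\theta)\le C\,|2LG\cap\{|q_\theta-c|\le3b\}|.$$
If the set on the right lies in $X_\theta$ up to a null set, then $\mathsf d_G(q_\theta)\le C\mathsf x_G(\theta)$. If it does not, (O) gives $\mathsf d_G(q_\theta)=\mathsf y_G(\theta)$. This proves the claim.

*Step 3: summation.* Fix $\theta$ and put $I=\int_{B_2}R_b[q_\theta]^{-p}$. Every real number is within $3b$ of at most seven labels. Hence
$$\sum_G\mathsf x_G\lesssim|X_\theta\cap B_2|\lesssim r^pI,\qquad\sum_G\mathsf y_G\lesssim\frac r{b^2}\,\mathsf D_{q_\theta}\big(\{R_b[q_\theta]>r\}\cap B_{7/4}\big).$$
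Fix $\ell$ with $\ell E(c,b)\subset B_{1/4}$ for all $c,b$. We may assume $r<\ell$. Let $\rho=\min(R_b[q_\theta],\ell)$, which is comparable to $R_b[q_\theta]$.

For $s=r,2r,4r,\dots$, cover $B_{7/4}\cap\{s<\rho\le2s\}$ by Lemma 2. By (11) and the local bound on dissipation, each core carries dissipation at most $Cb^2|P|/s$. Also $\sum_P|P|\lesssim s^pI$. Summing over $s$ gives
$$\mathsf D_{q_\theta}\big(\{R_b[q_\theta]>r\}\cap B_{7/4}\big)\lesssim b^2r^{p-1}I.$$
This proves (16).

*Step 4: iteration.* Put
$$W_i=\sup_{r>0}r^{-p}\,\mathbb E\big|\{R_{K^{-i}}[u_\theta]\le r\}\cap B_{3/2}\big|.$$
Cells of level $0$ show that $R_1\gtrsim1$ on $B_{3/2}$, so $W_0\le C$. By (16),
$$W_{i+1}\le c_1^{-1}(W_i+C_KK^{i\eta}).$$
Since $c_1$ is independent of $K$, we can choose $K^\eta\ge c_1^{-1}$. Then $W_i\le CK^{2i\eta}$. These weak-type bounds hold for every $p<1$, so they imply the integral bounds for every $p<1$. Finish with (9). ∎

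## 6. Proof of the Proposition

We use induction on $d$. For $d=0$, solutions are constant and (10) is trivial. Let $d\ge1$. Write $y$ for the last coordinate and $e$ for the last unit vector.

**Step 1: solutions independent of $y$.** Let $\mathcal C_0$ be the class of $\gamma$-solutions on $B_4$ of the form $u(z',y)=w(z')$. Then $w$ is a solution for the model field in one dimension fewer, and $E(c,b)$ projects onto the corresponding lower-dimensional set. Hence $R_b[u](z',y)\ge\min(R_b[w](z'),C^{-1})$ on $B_1$. By induction, $\mathcal C_0$ is good.

**Step 2: bounded variation in $y$.** Let $\mathcal U$ consist of the $\gamma$-solutions for which $\partial_yu$ is a finite measure on $B_2$. Take $\nu^u_{b,r}=|\partial_yu|$. For the model field $M_{c,b}e=b^de$, so
$$|\partial_yu_P|(B_4)\lesssim rb^{d-1}|\partial_yu|(P)/|P|.$$
Thus $(*)$ holds with $\mathcal C_0$, and Lemma 5 gives
$$\int_{B_1}R_b^{-p}\le C\big(1+|\partial_yu|(B_2)\big)b^{-\eta}. \tag{18}$$

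**Step 3: solutions that do not cross their translates.** For $0<\ell\le1/2$, let $\mathcal C_\ell$ consist of the $\gamma$-solutions on $B_4$ such that
$$\kappa[u,u(\cdot+se)]=0\quad\text{in }B_3\qquad\text{for all }|s|\le\ell.$$
We show that $\mathcal C_\ell$ is good. For $u\in\mathcal C_\ell$, put
$$u_\theta=u(\cdot+\theta\ell e),\qquad F(z,v)=|\{\theta\in(0,1):u_\theta(z)\le v\}|,$$
$$q_\theta(z)=\inf\{v:F(z,v)\ge\theta\}.$$
The family $(q_\theta)$ is ordered and has the same pointwise distributions as $(u_\theta)$.

On $B_{5/2}$ all the measures $\kappa[u_\theta,u_{\theta'}]$ vanish. Let $F^N$ be the empirical distribution function of $u_{1/N},\dots,u_{N/N}$, with quantiles $q^N_\theta$. By Lemma 1, each $q^N_\theta$ is a solution on $B_{5/2}$. By continuity of translation,
$$\mathbb E|q^N_\theta-q_\theta|=\int|F^N-F|\,dv\longrightarrow0\qquad\text{in }L^1(B_{5/2}).$$
So $q_\theta$ is a solution for a.e. $\theta$, and we discard the other $\theta$. Similarly,
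$$\mathbb E|q_\theta(z+se)-q_\theta(z)|=\int_{-1}^1|F(z+se,v)-F(z,v)|\,dv\le2|s|/\ell.$$
Fatou's lemma gives $\mathbb E|\partial_yq_\theta|(B_{5/2})\le C/\ell$.

Apply (18), after dilation, on finitely many balls of radius $1/8$ centred in $B_2$ and covering it. This verifies the hypothesis of Lemma 6. Finally, $R_b[u](z+\theta\ell e)\ge R_b[u_\theta](z)$ and $B_1-\theta\ell e\subset B_{3/2}$. So the conclusion of Lemma 6 shows that $\mathcal C_\ell$ is good.

**Step 4: arbitrary solutions.** Let $\mathcal U$ be the class of all $a^\circ$-solutions on $B_4$. Choose $\ell_1\le1$ with $\ell_1\|M_{c,1}^{-1}\|\le1/2$ for $|c|\le2$. Define
$$\nu^u_{b,r}=\frac1b\int_{|h|<\ell_1}\kappa[u,u(\cdot+\lambda rb^dh)]\,dh.$$
Let $\xi(c)$ be the last row of $M_{c,1}^{-1}$, and put $\ell=\ell_1\min_{|c|\le2}|\xi(c)|\in(0,1/2]$. We check $(*)$ with $\mathcal C_\ell$.

Take a sequence as in $(*)$. Pass to a subsequence for which $w_j=(u_j)_{P_j}\to w$ and the levels satisfy $c_j\to c$. Then $w$ is a $\gamma$-solution. The vectors
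$$\zeta_j(h)=b_j^dM_{c_j,b_j}^{-1}h=\operatorname{diag}(b_j^d,\dots,b_j,1)\,M_{c_j,1}^{-1}h$$
have length at most $1/2$ and converge to $(\xi(c)\cdot h)e$. By (12),
$$\int_{|h|<\ell_1}\kappa[w_j,w_j(\cdot+\zeta_j(h))](B_3)\,dh\longrightarrow0.$$
Lower semicontinuity of mass and Fatou's lemma give $\kappa[w,w(\cdot+se)]=0$ in $B_3$ for a.e. $|s|\le\ell$. Continuity in $s$, in the sense of distributions, gives this for all $|s|\le\ell$. So $w\in\mathcal C_\ell$.

For $s\le1$, define
$$\omega(s)=\sup\{\|u(\cdot+h)-u\|_{L^1(B_3)}:\ u\in\mathcal U,\ |h|\le s\}.$$
By (5), $\nu^u_{b,r}(B_2)\lesssim\omega(b^d)/b$. Lemma 5 therefore gives, for $\sigma\ge0$,
$$\omega(b^d)\lesssim b^{1-\sigma}\text{ for all }b\quad\Longrightarrow\quad\int_{B_1}R_b^{-p}\le C_{p,\eta}b^{-\sigma-\eta}\text{ for all }b,p,\eta. \tag{19}$$

**Step 5: self-improvement.** Let $\sigma_*$ be the infimum of those $\sigma>0$ for which $\int_{B_1}R_b^{-p}\le C_pb^{-\sigma}$ holds on $\mathcal U$ for all $p<1$. Since $\omega$ is bounded, (19) gives $\sigma_*\le1$.

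Let $\sigma>\sigma_*$. By dilation and covering, the same bound holds with $B_3$ in place of $B_1$. By (6), $|u(\cdot+h)-u|\le2b$ a.e. on $\{R_b>C|h|b^{-d}\}$. Hence
$$|\{z\in B_3:|u(z+h)-u(z)|>2b\}|\lesssim|h|^pb^{-d-\sigma}.$$
Integrate in $b$, using the trivial bound for $b<|h|^{p/(d+\sigma)}$. This gives $\omega(s)\lesssim s^{p/(d+\sigma)}$.

By (19), $\sigma_*\le1-dp/(d+\sigma)$. Letting $p\uparrow1$ and $\sigma\downarrow\sigma_*$, we obtain
$$\sigma_*\le\frac{\sigma_*}{d+\sigma_*}.$$
Since $d\ge1$, this forces $\sigma_*=0$. ∎

## 7. Proofs of Theorems 3 and 2

*Proof of Theorem 3.* We add dummy space variables. Let $a=(1,f')$. By the type assumption, there are smooth functions $\mu_j$ on $\mathbb R$ such that $a^{(k+1)}=\sum_{j=1}^k\mu_ja^{(j)}$ near $[-1,1]$. There the components of $a$ are linearly independent solutions of the scalar equation
$$g^{(k+1)}=\sum_{j=1}^k\mu_jg^{(j)}.$$
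Extend them to solutions on $\mathbb R$, and complete them to a fundamental system $\hat a:\mathbb R\to\mathbb R^{k+1}$. Its Wronskian never vanishes, so $\hat a$ is a field.

The function $U(t,x,x')=u(t,x)$, with $x'\in\mathbb R^{k-d}$, is an $\hat a$-solution on a bounded neighbourhood of $D\times[0,1]^{k-d}$ in $\{t>0\}$. The Proposition, dilation and covering give
$$\int_{D\times[0,1]^{k-d}}R_b[U]^{-p}\le Cb^{-\eta}.$$
For a large constant $C_1$, let
$$Z_{b,r}=\{z\in D:\ R_b[U](z,x')\le C_1r\text{ for all }x'\in[0,1]^{k-d}\}.$$
The set $\{R_b>C_1r\}$ is open, so $Z_{b,r}$ is closed. Chebyshev's inequality gives the measure bound.

Above any $z\in D\setminus Z_{b,r}$ lies the centre of a $(b,C_1r)$-cell of $U$. Its level is within $2b$ of some $c\in b\mathbb Z\cap[-1,1]$, so $|U-c|\le3b$ on it. By (6) and (7), its projection contains $z+r\Pi(c,b)$ if $C_1$ is large. ∎

*Proof of Theorem 2.* By the type assumption, $\Pi(c,b)$ contains a ball of radius $b^k/C$ about $0$. Theorem 3 with $r=2C|h|b^{-k}$ gives
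$$|\{z\in D:|u(z+h)-u(z)|>6b\}|\lesssim|h|^pb^{-kp-\eta}.$$
Choose $\eta<k(1-p)$ and integrate against $b^{k-1}db$. We obtain $\|u(\cdot+h)-u\|_{L^k(D)}^k\lesssim|h|^p$ for every $p<1$.

For a fixed time $t$, local $L^1$ contraction [Kr] bounds the spatial modulus of continuity of $u(t)$ on a ball by its average over $[t/2,t]$ on a larger ball. This gives the last assertion. ∎

## 8. Proof of Theorem 1

### Upper bound

Fix $p<1$. We encode $u_0$ with $O(\varepsilon^{-Q}\log^2(1/\varepsilon))$ bits and decode $S_Tu_0$ with error $O(\varepsilon^p)$. Since $p$ is arbitrary, this suffices.

*Tiles.* For each $c\in[-1,1]$ there are indices $1\le j_1<\dots<j_d\le k$ with
$$\sum_ij_i\le Q,\qquad\big|\det\big(f^{(j_1+1)}(c),\dots,f^{(j_d+1)}(c)\big)\big|\ge C^{-1}.$$
Indeed, the indices $k_i(v)$ work for all $c$ near $v$, and $[-1,1]$ is compact.

For dyadic $b\in[\varepsilon,1]$, put $r_b=\varepsilon/b$. For each $c\in b\mathbb Z\cap[-1,1]$, tile $\mathbb R^d$ by translates of the parallelepiped with edges $r_bb^{j_i}f^{(j_i+1)}(c)$. Keep the tiles that meet $[0,1]^d$, and label them $(b,c)$. Each tile has diameter $O(\varepsilon)$ and volume at least
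$$C^{-1}\varepsilon^db^{Q-d}\ge C^{-1}\varepsilon^Q.$$
There are $O(\varepsilon^{-Q-1})$ labelled tiles in all.

At time $t$, *mark* a tile if $|u(t)-c|\le3b$ a.e. on it. For fixed $b$, almost every point lies in at most seven marked tiles, so there are $O(\varepsilon^{-Q})$ of them. The list of all marked tiles therefore takes $O(\varepsilon^{-Q}\log^2(1/\varepsilon))$ bits.

This list determines a function $w_t$ on $[0,1)^d$, extended periodically. Its value at $x$ is the label $c$ of a marked tile containing $x$ with the smallest $b$, ties being broken by a fixed rule. All tiles with $b=1$ are marked, so $w_t$ is well defined.

*Choice of time.* Apply Theorem 3 with $D=[T/2,T]\times[0,1]^d$ and $\eta<1-p$. Since $u$ is continuous in time with values in $L^1$, an a.e. bound on an open set holds on each time slice of that set. Thus, if $(t,x)\in D\setminus Z_{b,2r_b}$, then $x$ lies in a marked tile with parameter $b$. Hence
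$$\|u(t)-w_t\|_1\lesssim\varepsilon+\sum_bb\,\big|\{x:(t,x)\in Z_{b,2r_b}\}\big|.$$
The average of the right side over $t\in[T/2,T]$ is at most a constant times
$$\varepsilon+\sum_bb\,(\varepsilon/b)^pb^{-\eta}\lesssim\varepsilon^p.$$
So there is a time $t\in[T/2,T]$ with $\|u(t)-w_t\|_1\lesssim\varepsilon^p$.

*Encoder and decoder.* The encoder stores the marked tiles at this time, together with $t'=\varepsilon^{2k}\lfloor t/\varepsilon^{2k}\rfloor$. The decoder outputs $S_{T-t'}w_t$.

By contraction, $\|u(\tau+s)-u(\tau)\|_1$ is nonincreasing in $\tau$. Theorem 2 therefore gives $\|u(T+s)-u(T)\|_1\lesssim s^{1/(2k)}$ for small $s\ge0$. Using contraction once more,
$$\|S_{T-t'}w_t-u(T)\|_1\le\|w_t-u(t)\|_1+\|u(T+t-t')-u(T)\|_1\lesssim\varepsilon^p.$$

### Lower bound

Let $v_0$ attain the maximum defining $Q$. Write $k_i=k_i(v_0)$ and $e_i=f^{(k_i+1)}(v_0)$. These vectors form a basis, and Taylor's formula gives
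$$f'(v)-f'(v_0)=\sum_iO(|v-v_0|^{k_i})\,e_i.$$
For small $b$, choose a sign with $v_0\pm b\in[-1,1]$, and substitute
$$x=tf'(v_0)+\sum_ib^{k_i}y_ie_i,\qquad u=v_0\pm bw.$$
Then (1) becomes a conservation law for $w(t,y)$ whose speeds are bounded, independently of $b$, for $0\le w\le1$.

Take $w(0)=\mathbf 1_{[0,1]^d}$. Up to time $T$, the solution is nonnegative, has mass $1$, and is supported in the interior of a fixed cube. In the original variables it is a bump on the background $v_0$, of mass $\mu\asymp b^{1+Q}$. It lies in a parallelepiped of volume $\asymp b^Q$ and diameter $O(b)$, moving with velocity $f'(v_0)$.

The torus contains $N\asymp b^{-Q}$ disjoint translates of this parallelepiped. For each word in $\{0,1\}^N$, switch on the corresponding bumps. Their supports stay disjoint, so the result is an entropy solution. Two words at Hamming distance $j$ give solutions at $L^1$ distance $j\mu$ at time $T$.

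By the Gilbert–Varshamov bound, there are $2^{N/C}$ words at mutual distance at least $N/4$. Hence $\mathcal K_T$ contains $2^{b^{-Q}/C}$ functions at mutual distance at least $b/C$. Taking $b$ to be a large multiple of $\varepsilon$ gives $H_\varepsilon\ge C^{-1}\varepsilon^{-Q}$. ∎
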